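\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}\def\F{{\mathbb F}}
\def\E{{\sf E}}\def\Pr{{\sf P}}\def\eps{\varepsilon}
\def\GL{{\rm GL}}\def\g{{\mathfrak g}}\def\uu{{\mathbf u}}
\def\DD{{\cal D}}\def\KK{{\cal K}}\def\LL{{\cal L}}\def\NN{{\cal N}}
\def\QQ{{\cal Q}}\def\WW{{\cal W}}\def\ZZ{{\cal Z}}

\title{Limits of Colored Abelian Groups and a Positivstellensatz for
Linear Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The densities of linear patterns in a coloring of a finite abelian
group are invariant under invertible changes of variables,
multiplicative, and reflection positive. We prove that these three
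conditions characterize the limits of such densities. Equivalently,
every ergodic $\GL_\infty(\Z)$-invariant random coloring of $\Z^\infty$
is a limit of colorings of finite abelian groups. With $\Q$ in place of
$\Z$ we get exactly the limits of colorings of cyclic groups of prime
order. The linear forms may be arbitrary, and need not have finite
complexity.

It follows that the Cauchy--Schwarz method is complete for linear
patterns. If an inequality between pattern densities holds in all
finite abelian groups, or holds asymptotically in $\Z/p\Z$, then after
adding any positive constant it becomes a sum of squares, modulo
changes of variables.
\end{abstract}

\tableofcontents

\section{Introduction}

Subgraph densities obey a few formal rules, and Lov\'asz and Szegedy
\cite{LSz1} proved that every graph parameter obeying these rules is a
limit of densities in finite graphs. Razborov \cite{Raz} proved the
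corresponding fact for flag algebras. By duality, every valid linear
inequality between subgraph densities can be approximated by sums of
squares \cite{LSz2}. Results of this kind cannot be taken for granted.
For graphs of bounded degree the analogous statement is the
Aldous--Lyons conjecture, which is false \cite{BCLV,BCV}.

We study the same question in additive combinatorics. Here one colors a
finite abelian group and counts the color patterns on systems of linear
forms, such as $(x,y,x+y)$ or $(x,x+y,x+2y,x+3y)$. Three rules are
evident. An invertible change of variables does not alter a density,
patterns in disjoint sets of variables are independent, and squares have
nonnegative averages. Do these rules account for all asymptotic
constraints on the densities?

For the groups $\F_q^n$ with $q$ fixed, the answer is yes, for the same
reason as for graphs. An abstract solution of the rules is a random
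coloring of $\F_q^\infty$, and its restriction to $\F_q^n$ is the
required finite example. Ru\'e and Spiegel \cite{RS} developed flag
algebras in this setting. Limit objects were described by Hatami, Hatami
and Hirst \cite{HHH}, and by Candela, Gonz\'alez-S\'anchez and Szegedy
\cite{CGS}.

This argument is not available for the class of all finite abelian
groups, or for the groups $\Z_p=\Z/p\Z$ with $p\to\infty$. An abstract
solution is then a random coloring of $\Z^\infty$ or $\Q^\infty$, and
these groups have no nontrivial finite subgroups. Cutting out a box and
identifying its opposite faces does not help, because a positive
fraction of all sums leave the box. Much is known about the passage from
finite groups to a limit. Szegedy \cite{Sz1,Sz2} constructed limit
objects, and Candela and Szegedy \cite{CSz} represented both limits and
cubic exchangeable measures by nilspaces. Croot \cite{Cr} and Candela
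and Sisask \cite{CS} proved that minimal densities in $\Z_p$ converge,
for three-term progressions and for systems of finite complexity,
respectively. Invariant random subsets of $\Z^n$ have also been studied
by Fr\k{a}czyk and Machado \cite{FM}. We need the passage back, from an
abstract solution to finite groups, and we know of no earlier result
providing it for either of these two classes.

Our main result (Theorem \ref{THM:MAIN}) answers the question
affirmatively for both classes. More generally, it applies to the groups
whose orders avoid any prescribed set of primes. The only difference
between the cases is the ring over which variables may be changed.

As an application we get a Positivstellensatz (Theorem \ref{THM:POS}).
Consider, for example, the least possible density of monochromatic
$k$-term progressions in an $r$-coloring of $\Z_p$. For all $k$ and $r$,
the lower bounds provable by sums of squares converge to its limit as
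$p\to\infty$. Over all finite abelian groups, the infimum of any rational
combination of pattern densities is computable to any precision. In
contrast, Li \cite{Li}, building on Hatami and Norine \cite{HN}, showed
that it is undecidable whether such an infimum is nonnegative.

The formal part of our argument, which leads from flat squares to an
invariant measure and then dualizes, is that of \cite{LSz2}. The main
work is the construction of the finite groups in Section \ref{SEC:APPROX}.
It relies on two deep results, the inverse theorem of Green, Tao and
Ziegler \cite{GTZ} and the equidistribution theorem of Green and Tao
\cite{GT2}. We also use several known ideas: dual functions and
characteristic factors \cite{HK}, Altman's treatment of general linear
forms in the Lie algebra \cite{Alt}, and periodic nilsequences
\cite{CS,Man}. We prove the versions that we need. The proof gives no
bounds on the sizes of the groups or of the sums of squares.

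\section{Preliminaries}

\subsection{Patterns and their densities}

We fix a finite set $C$ of colors and a set $\Pi$ of primes, and put
$R=\Z[1/\ell:\ \ell\in\Pi]$. The main cases are $R=\Z$, when $\Pi$ is
empty, and $R=\Q$, when $\Pi$ contains all primes. A positive integer is
{\it $\Pi$-free} if it has no prime factor in $\Pi$. A sequence of finite
abelian groups is {\it admissible} if each prime in $\Pi$ divides the
orders of only finitely many of its members. We write $[N]=\{1,\dots,N\}$
and $\Z_M=\Z/M\Z$. The letters $p$ and $\ell$ denote primes, and
$\E_{x\in B}$ is the average over $B$.

Let $V$ be the free $R$-module with basis $e_1,e_2,\dots$. It contains
$R^k$ and $\Z^k$ for every $k$. Let $\GL=\bigcup_k\GL_k(R)$, where
$\GL_k(R)$ fixes $e_{k+1},e_{k+2},\dots$. We regard $v\in R^k$ as the
linear form $v\cdot a=\sum_i v_ia_i$. It can be evaluated on any finite
abelian group whose order is prime to its denominators.

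A {\it pattern} is a coloring of a finite subset of $V$. We identify it
with the indicator function of the set of its extensions in $\Omega=C^V$.
A {\it quantum pattern} is a real linear combination of patterns, that
is, a function on $\Omega$ depending on finitely many coordinates. Quantum
patterns form an algebra $\QQ$. We say that $h\in\QQ$ {\it has variables
in $I$} if it depends only on coordinates in the span of
$\{e_i:\ i\in I\}$. If $h$ has variables in $[k]$, its {\it density} in a
coloring $f:\ A\to C$ is
\[
t(h,f)=\E_{a\in A^k}\,h\bigl(v\mapsto f(v\cdot a)\bigr).
\]
Along an admissible sequence, this is defined from some point on.

For $\gamma\in\GL$, put $h^\gamma(X)=h(X\circ\gamma)$. We write
$h\equiv h'$ if $h-h'$ is a sum of terms of the form $g-g^\gamma$, with
$g\in\QQ$ and $\gamma\in\GL$. The substitution $a\mapsto\gamma^\top a$
shows that in this case $t(h,f)=t(h',f)$ from some point on, along any
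admissible sequence.

Let $h$ have variables in $[k]$, and let $0\le j\le k$. Obtain $h'$ from
$h$ by giving new names to the variables $j+1,\dots,k$. We call $hh'$ a
{\it square}. Its density is nonnegative, since it equals
$\E_{a_1,\dots,a_j}(\E_{a_{j+1},\dots,a_k}h)^2$. The squares with $j=k$
are the functions $h^2$, and we call them {\it flat}.

\subsection{Pattern parameters}

A {\it parameter} is a linear functional $\Phi$ on $\QQ$ such that
$\Phi(1)=1$ and $\Phi(h^\gamma)=\Phi(h)$ for all $h$ and $\gamma$. It is
{\it multiplicative} if $\Phi(hh')=\Phi(h)\Phi(h')$ whenever $h$ and $h'$
have disjoint sets of variables. It is {\it reflection positive} if it is
nonnegative on all squares, and {\it flatly reflection positive} if it is
nonnegative on all flat squares. A linear functional $\Phi$ is the
{\it limit} of a sequence of colorings $f_m$ if $t(h,f_m)\to\Phi(h)$ for
every $h\in\QQ$.

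\subsection{Random colorings}

A random element $X$ of $\Omega$ is {\it invariant} if $X\circ\gamma$ has
the same distribution as $X$ for every $\gamma\in\GL$. It is {\it local}
if its restrictions to the spans of disjoint sets of basis vectors are
independent. An invariant $X$ is {\it ergodic} if every $\GL$-invariant
event has probability $0$ or $1$. As for any action of a countable group,
the ergodic distributions are the extreme points of the set of invariant
ones.

A tuple $x=(x_1,\dots,x_k)$ in $V$ is {\it unimodular} if some
$\gamma\in\GL$ maps $e_i$ to $x_i$ for all $i$. For integer vectors, this
means linear independence over $\Q$ and modulo every $\ell\notin\Pi$. A
single unimodular vector is called {\it primitive}.

Let $X$ be invariant. An {\it observable of rank $k$} is a bounded
measurable function $W$ on $\Omega$ such that $W(X\circ\gamma)=W(X)$
almost surely, whenever $\gamma$ fixes $e_1,\dots,e_k$. For a unimodular
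$k$-tuple $x$ we put $W[x]=W(X\circ\gamma)$, where $\gamma e_i=x_i$. Up to
a null set, this does not depend on the choice of $\gamma$. We have
$W[\gamma x](X)=W[x](X\circ\gamma)$ for all $\gamma\in\GL$. Hence the
joint distribution of several such variables is unchanged if the same
$\gamma$ is applied to all their arguments.

\begin{lemma}\label{LEM:AVG}
Let $W$ be an observable of rank $k$ with $|W|\le1$, and let
$0\le j\le k$. There is an observable $\overline W$ of rank $j$, with
$|\overline W|\le 1$, that has the following properties.

{\rm(a)} $\E(WZ)=\E(\overline WZ)$ for every observable $Z$ of rank $j$.

{\rm(b)} Let $x$ be a unimodular $j$-tuple. Let $y,y'$ be independent,
identically distributed random $(k-j)$-tuples, independent of $X$, such
that $(x,y,y')$ is unimodular with probability at least $1-\delta$. Then
\[
\E\,\bigl|\E_yW[x,y]-\overline W[x]\bigr|\le2\sqrt\delta.
\]
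Here $W[x,y]$ may be given any value in $[-1,1]$ when $(x,y)$ is not
unimodular.
\end{lemma}

\begin{proof}
We may assume $j<k$. Split $e_{j+1},e_{j+2},\dots$ into consecutive blocks
$y_1,y_2,\dots$ of length $k-j$, and put $W_l=W[e_1,\dots,e_j,y_l]$. Then
$\E(W_lW_{l'})$ has the same value $c$ for all $l\ne l'$. So the averages
of the $W_l$ converge in $L^2$ to some $\overline W$, and
$\E(\overline W^2)=\E(W_1\overline W)=c$. An element of $\GL$ fixing
$e_1,\dots,e_j$ preserves all but finitely many $W_l$, so $\overline W$ has
rank $j$. Since $\E(W_lZ)$ does not depend on $l$, we get (a).

For a fixed unimodular tuple $(x,y,y')$, invariance gives
\[
\E\bigl((W[x,y]-\overline W[x])(W[x,y']-\overline W[x])\bigr)=c-c-c+c=0.
\]
For other tuples the left side is at most $4$. Averaging over $y,y'$
proves (b).
\end{proof}

If $X$ is ergodic and $j=0$, then $\overline W$ is the constant $\E W$.
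The next lemma supplies the unimodular tuples.

\begin{lemma}\label{LEM:UNI}
For every $r$ there are numbers $\delta_n\to0$ such that the following
holds for all $N\ge3$. If $v\in\Z^n$ is primitive, $\|v\|_\infty\le N$, and
$x_1,\dots,x_r$ are independent and uniform in $[N]^n$, then
$(v,x_1,\dots,x_r)$ is unimodular with probability at least $1-\delta_n$.
\end{lemma}

\begin{proof}
Suppose that the first $j\le r$ vectors form a unimodular tuple. The next
one lies in their rational span with probability at most $N^{j-n}$. If it
does not, then it can spoil unimodularity only by lying in their span
modulo some $\ell\notin\Pi$. This $\ell$ divides a nonzero minor, so
$\ell\le(j+1)!N^{j+1}$. On a $j$-dimensional subspace, some $j$
coordinates determine the others, so for a given $\ell$ the probability
is at most $(\lceil N/\ell\rceil/N)^{n-j}$. Treating $\ell\le N$ and
$\ell>N$ separately, we bound the probability of failure by
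\[
N^{j-n}+\sum_\ell\min(2/3,2/\ell)^{n-j}+(j+1)!\,N^{2j+1-n}.
\]
This tends to $0$ as $n\to\infty$, uniformly for $N\ge3$.
\end{proof}

\subsection{Uniformity norms and nilsequences}\label{SEC:NIL}

We need two standard consequences of the Cauchy--Schwarz inequality (see
\cite{Tao}). Let $F,b_1,\dots,b_s$ be real functions on $[J]^s$, where
$|b_i|\le1$ and $b_i$ does not depend on the $i$-th coordinate. Then
\begin{equation}\label{EQ:BOX}
\Bigl|\E_l\,F(l)\prod_ib_i(l)\Bigr|^{2^s}\le
\E_{l^0,l^1}\prod_{\omega\in\{0,1\}^s}
F(l_1^{\omega_1},\dots,l_s^{\omega_s}).
\end{equation}
Next, let $\psi_0,\dots,\psi_r$ be affine forms over $\Z_P$, with $P$
prime, such that the linear part of $\psi_0$ is not a multiple of the
linear part of any other $\psi_i$. If $|f_1|,\dots,|f_r|\le1$, then
\begin{equation}\label{EQ:GVN}
\Bigl|\E_y\prod_{i=0}^rf_i(\psi_i(y))\Bigr|\le\|f_0\|_{U^r(\Z_P)},
\end{equation}
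where $U^r$ is the Gowers norm.

Let $\g$ be a real nilpotent Lie algebra with a rational structure, and
let $G=\exp\g$ be its simply connected group. A {\it lattice} is a
discrete cocompact subgroup $\Gamma$ of $G$ consisting of rational points.
The following facts can be found in \cite[Chapter 5]{CG}. If $\Lambda$ is
the integer span of a rational basis of $\g$, then $\exp\Lambda$ generates
a lattice, and every lattice contains a set $\exp\Lambda$ of this kind.
Any two lattices are commensurable. A lattice meets a connected rational
subgroup in a lattice of that subgroup. Integrals over $G/\Gamma$ are
taken with respect to the invariant probability measure.

A {\it filtration} is a chain of rational subalgebras
$\g=\g_{(0)}=\g_{(1)}\supseteq\g_{(2)}\supseteq\cdots$, eventually zero,
with $[\g_{(i)},\g_{(j)}]\subseteq\g_{(i+j)}$. A {\it polynomial sequence}
is a map $g:\ \Z^n\to G$ with $\log g(x)=\sum_\alpha A_\alpha x^\alpha$,
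where $A_\alpha\in\g_{(|\alpha|)}$. By the Baker--Campbell--Hausdorff
formula, polynomial sequences form a group, and they are the same as
those in \cite{GT1,GT2}.

Consider maps from $\Z^n$ to a fixed compact subset of a Euclidean space.
A set of such maps is a {\it nil-family} if all its members have the form
$F(g(x)\Gamma)$, where the filtered $G/\Gamma$ is fixed, $F$ belongs to a
fixed equicontinuous set, and $g$ is a polynomial sequence. Composing the
members with arbitrary integer affine maps gives a nil-family again. So
does applying a fixed continuous function to a fixed number of members.

The first result we quote is a weak form of the regularity lemma of Green
and Tao \cite[Proposition 2.7]{GT1}, which rests on the inverse theorem
\cite{GTZ}. (Their $L^2$-small term is bounded, and hence also small in
$U^r$. Their finitely many nilmanifolds can be replaced by their product.
We do not use their counting lemma.)

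\begin{theorem}\label{THM:REG}
For all $r\ge2$ and $\delta>0$ there is a nil-family of functions
$\Z\to[-1,1]$ with the following property. For every finite interval
$I\subset\Z$ and every $\phi:\ I\to[-1,1]$, it contains a function $\psi$
such that $\|(\phi-\psi)1_I\|_{U^r(\Z_P)}\le\delta$ for all $P\ge2^r|I|$.
\end{theorem}

To state the second result, fix a nonprincipal ultrafilter on the
positive integers. From now on, limits in $m$ are taken along this
ultrafilter, and ``for most $m$'' means for a set of $m$ belonging to it.
Let $N_m\to\infty$, and let $P_m$ be real polynomials of bounded degree in
a fixed number of variables. We call $(P_m)$ {\it degenerate at scale
$N_m$} if there is a positive integer $D$ such that, for most $m$, every
coefficient of every degree $j\ge1$ is within $DN_m^{-j}$ of $\frac1D\Z$.
Degeneracy is preserved if we discard a fixed set of monomials, identify
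variables, multiply by a rational constant, or change the scale by a
bounded factor. For a fixed integer vector $z$ and a fixed $M\ge1$, the
sequence $P_m(z+Mx)$ is degenerate if and only if $P_m(x)$ is.

The following is a qualitative form of \cite[Theorem 8.6]{GT2}, in the
case of equal side lengths, which is proved in the erratum to that paper.

\begin{theorem}\label{THM:EQUI}
Let $g_m:\ \Z^n\to G$ be polynomial sequences for a fixed filtered
$G/\Gamma$. Suppose that $\eta(\log g_m)$ is not degenerate at scale $N_m$
for any nonzero rational linear functional $\eta$ on $\g$ vanishing on
$[\g,\g]$. Then for every continuous $F$,
\[
\lim_m\E_{x\in[N_m]^n}F(g_m(x)\Gamma)=\int_{G/\Gamma}F.
\]
\end{theorem}

\section{Characterization of the limits}

\subsection{The main theorem}

\begin{theorem}\label{THM:MAIN}
For a linear functional $\Phi$ on $\QQ$, the following are equivalent:

\smallskip
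{\rm(a)} $\Phi$ is a multiplicative, reflection positive parameter;

\smallskip
{\rm(b)} $\Phi$ is a multiplicative, flatly reflection positive parameter;

\smallskip
{\rm(c)} $\Phi(h)=\E h(X)$ for an invariant, local random coloring $X$;

\smallskip
{\rm(d)} $\Phi(h)=\E h(X)$ for an invariant, ergodic random coloring $X$;

\smallskip
{\rm(e)} $\Phi$ is a limit of colorings of an admissible sequence of
finite abelian groups.

\smallskip\noindent
If $R=\Q$, they are also equivalent to

\smallskip
{\rm(f)} there are colorings $f_p$ of $\Z_p$, one for each prime $p$,
whose limit is $\Phi$.
\end{theorem}

The substance of the theorem is the following statement, which we prove
in Section \ref{SEC:APPROX}.

\begin{theorem}\label{THM:APPROX}
Let $X$ be invariant and ergodic, let $\WW\subset V$ be finite, and let
$\eps>0$. Then there are an integer $n$ and a $\Pi$-free integer $M$ such
that, for every sufficiently large prime $p$, some coloring $f$ of
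$\Z_M^n\times\Z_p$ satisfies $|t(h,f)-\E h(X)|\le\eps$ for all
$h:\ \Omega\to[0,1]$ depending only on the coordinates in $\WW$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{THM:MAIN}]
(a)$\Rightarrow$(b) is immediate.

\smallskip
(b)$\Rightarrow$(c): A pattern is its own square, so $\Phi$ is nonnegative
on patterns. Thus $\Phi$ defines compatible probability distributions on
the colorings of the finite subsets of $V$. By Kolmogorov's theorem they
come from a random coloring $X$. It is invariant because $\Phi$ is a
parameter, and local because $\Phi$ is multiplicative.

\smallskip
(c)$\Rightarrow$(d): Let $B$ be an invariant event, and choose $h\in\QQ$
with $0\le h\le1$ and $\E|h-1_B|\le\eps$. Let $h'$ be a copy of $h$ in new
variables. Then $\E|h'-1_B|\le\eps$ as well, and $\E(hh')=(\E h)^2$. Hence
$|\Pr(B)-\Pr(B)^2|\le4\eps$ for every $\eps>0$.

\smallskip
(d)$\Rightarrow$(e): Apply Theorem \ref{THM:APPROX} with $\WW$ exhausting
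$V$, with $\eps\to0$, and with $p\to\infty$. The resulting sequence of
groups is admissible. If $R=\Q$, then $M=1$, and letting $\WW$ and $\eps$
change slowly enough with $p$ gives (f). Clearly (f) implies (e).

\smallskip
(e)$\Rightarrow$(a): Each identity or inequality required in (a) holds
for $t(\cdot,f_m)$ when $m$ is large, and so it holds in the limit.
\end{proof}

\subsection{Mixtures}

Without multiplicativity we get the convex hull of the limits. We give
the set of parameters the topology of pointwise convergence.

\begin{prop}\label{PROP:MIX}
For a parameter $\Phi$, the following are equivalent:

\smallskip
{\rm(a)} $\Phi$ is reflection positive;

\smallskip
{\rm(b)} $\Phi$ is flatly reflection positive;

\smallskip
{\rm(c)} $\Phi(h)=\E h(X)$ for an invariant random coloring $X$;

\smallskip
{\rm(d)} $\Phi$ is in the closed convex hull of the limits of colorings
of admissible sequences.
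\end{prop}

\begin{proof}
We get (a)$\Rightarrow$(b)$\Rightarrow$(c) as above. The invariant
distributions form a compact convex set whose extreme points are ergodic.
So (c)$\Rightarrow$(d) follows from the Krein--Milman theorem and Theorem
\ref{THM:MAIN}. Finally, reflection positivity is a closed convex
condition, which gives (d)$\Rightarrow$(a).
\end{proof}

\section{Construction of the finite colorings}\label{SEC:APPROX}

Throughout this section $X$ is invariant and ergodic. We first replace
$X$ by a structured part that has the same statistics on pairwise
non-proportional forms. On a large box in $\Z^n$, this part is close to a
member of a nil-family. On a suitable much smaller box, that member is
equidistributed, and so it can be exchanged for a periodic one. In the
last step we restore the correlations between proportional forms.

\subsection{Dual observables}

Let $\phi$ be an observable of rank $1$ with $|\phi|\le1$, and let
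$a=(a_1,\dots,a_s)$ be a tuple of nonzero integers, $s\ge1$. Then
\begin{equation}\label{EQ:CUBE}
W=\prod_{\omega\in\{0,1\}^s\setminus\{0\}}
\phi\Bigl[e_1+\sum_{i=1}^s\omega_ia_ie_{i+1}\Bigr]
\end{equation}
is an observable of rank $s+1$. Let $\DD^a\phi$ be the observable
$\overline W$ given by Lemma \ref{LEM:AVG} with $j=1$. We call it a
{\it dual observable}. Let $\ZZ$ be the $\sigma$-algebra generated by all
dual observables. Every bounded $\ZZ$-measurable function is an observable
of rank $1$.

\begin{lemma}\label{LEM:CHAR}
Let $u_1,\dots,u_q\in\Z^k$ be primitive and pairwise non-proportional, and
let $\phi_1,\dots,\phi_q$ be observables of rank $1$. Put
$\tilde\phi_i=\E(\phi_i\mid\ZZ)$. Then
\[
\E\prod_i\phi_i[u_i]=\E\prod_i\tilde\phi_i[u_i].
\]
\end{lemma}

\begin{proof}
The case $q=1$ is clear, so let $s=q-1\ge1$. Replacing the factors one at
a time, it suffices to show that $c=\E\prod_i\phi_i[u_i]$ vanishes if
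$|\phi_i|\le1$ for all $i$ and $\E(\phi_1\mid\ZZ)=0$.

For $i\in[s]$, choose a linear functional $w_i$ on $R^k$ with integer
coefficients such that $w_i(u_{i+1})=0$ and $a_i=w_i(u_1)\ne0$. Take $sJ$
distinct basis vectors $e_{i,l}$ ($i\in[s]$, $l\in[J]$) outside $R^k$. For
$l\in[J]^s$, let $\gamma_l\in\GL$ map $u\in R^k$ to
$u+\sum_iw_i(u)e_{i,l_i}$ and fix the basis vectors outside $R^k$. By
invariance,
\[
c=\E\Bigl(\E_l\prod_j\phi_j[\gamma_lu_j]\Bigr).
\]
The factor with $j=i+1$ does not depend on $l_i$. So Jensen's inequality
and \eqref{EQ:BOX} give
\[
|c|^{2^s}\le\E_{l^0,l^1}\,\E\prod_{\omega\in\{0,1\}^s}
\phi_1\Bigl[u_1+\sum_ia_ie_{i,l_i^{\omega_i}}\Bigr].
\]
Suppose that $l^0_i\ne l^1_i$ for all $i$. Then the vector
$u_1+\sum_ia_ie_{i,l_i^0}$ and the $s$ differences $e_{i,l_i^1}-e_{i,l_i^0}$
form a unimodular tuple. Hence the inner expectation equals
$\E(\phi_1W)$, where $W$ is defined by \eqref{EQ:CUBE} with $\phi=\phi_1$.
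By Lemma \ref{LEM:AVG}(a) this is $\E(\phi_1\DD^a\phi_1)=0$. Thus
$|c|^{2^s}\le s/J$, and $J$ is arbitrary.
\end{proof}

\subsection{Dual functions on a box}

For $\phi:\ \Z^n\to[-1,1]$ we define the finite counterpart of a dual
observable by
\[
\DD^a_N\phi(x)=\E_{y,y'\in([N]^n)^s}
\prod_{\omega\in\{0,1\}^s\setminus\{0\}}
\phi\Bigl(x+\sum_i\omega_ia_i(y_i+y_i')\Bigr).
\]
The point of the next lemma is that the nil-family does not depend on the
measure $\nu$, which will be concentrated on a very small part of the box.

\begin{lemma}\label{LEM:DUAL}
Given $n$, $a$ and $\eps>0$, there is a nil-family of functions
$\Z^n\to[-1,1]$ with the following property. For every large $N$, every
$\phi:\ \Z^n\to[-1,1]$, and every probability measure $\nu$ on
$\Z^n\cap[-N,N]^n$, it has a member $\psi$ with
$\int|\DD_N^a\phi-\psi|\,d\nu\le\eps$.
\end{lemma}

\begin{proof}
Let $c=1+2\sum_i|a_i|$ and $B=2cN+1$. For $x\in[-N,N]^n$, the value
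$\DD_N^a\phi(x)$ involves $\phi$ only on $[-cN,cN]^n$. The homomorphism
$\iota(x)=\sum_ix_iB^{i-1}$ maps the integer points of this box
bijectively onto an interval $I$ of length $B^n$. Put $r=2^s-2+2s$, and
choose a prime $P$ between $2^rB^n$ and $2^{r+1}B^n$. Then
$P/N^n\le\kappa=2^{r+1}(3c)^n$. Theorem \ref{THM:REG}, applied to
$\phi\circ\iota^{-1}$ with a number $\delta$ to be chosen, gives a function
$\psi_0$.

Fix $x\in[-N,N]^n$, and write
$\DD_N^a\phi(x)-\DD_N^a(\psi_0\circ\iota)(x)$ as a sum of $2^s-1$ terms by
replacing one factor at a time. Each term is $(P/N^n)^{2s}$ times an
average over $y,y'\in\Z_P^s$. In this average, bounded functions are
evaluated at the $2^s-1$ forms $\iota(x)+\sum_i\omega_ia_i(y_i+y_i')$, and
the indicator of $\iota([N]^n)$ is evaluated at the $2s$ forms $y_i,y_i'$.
For large $N$ the $a_i$ are nonzero modulo $P$, so the linear parts of
these $r+1$ forms have distinct nonempty supports. One of the functions
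is $(\phi\circ\iota^{-1}-\psi_0)1_I$. Hence \eqref{EQ:GVN} gives
\[
|\DD_N^a\phi(x)-\DD_N^a(\psi_0\circ\iota)(x)|\le2^s\kappa^{2s}\delta.
\]
Choose $\delta$ so that the right side is $\eps/2$.

Now take $J=\lceil4/\eps^2\rceil$ independent samples of $(y,y')$. Let
$\psi$ be obtained from $\DD_N^a(\psi_0\circ\iota)$ by averaging over these
samples only. For each $x$, the expected absolute error is at most
$J^{-1/2}\le\eps/2$. So for some choice of the samples, the integral of
the absolute error against $\nu$ is at most $\eps/2$. Finally, $\psi$ is a
fixed polynomial in $J(2^s-1)$ translates of $\psi_0\circ\iota$. It
therefore lies in a nil-family that depends only on $n$, $a$ and $\eps$.
\end{proof}

\subsection{Graded nilmanifolds}

We call $G$ {\it graded} if $\g=\bigoplus_{j\ge1}\g_j$, with rational
summands satisfying $[\g_i,\g_j]\subseteq\g_{i+j}$. A graded group is
filtered by $\g_{(j)}=\bigoplus_{i\ge j}\g_i$. Let $G[n]$ be the set of maps
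$\exp\sum_jP_j(x)$, where $P_j$ is a homogeneous polynomial of degree $j$
in $n$ variables with coefficients in $\g_j$. Under pointwise
multiplication, $G[n]$ is again a graded group with a rational structure.

For a lattice $\Gamma$ in $G$, let $\Gamma[n]$ consist of those $g\in G[n]$
that map $\Z^n$ into $\Gamma$. Choose $\Lambda$ with
$\exp\Lambda\subseteq\Gamma$, spanned by a rational basis of homogeneous
elements. Then $\Gamma[n]$ contains all members of $G[n]$ with coefficients
in $\Lambda$. It is discrete and rational, since a polynomial can be
recovered from finitely many values. So $\Gamma[n]$ is a lattice. For each
$u\in\Z^n$, the map $g\Gamma[n]\mapsto g(u)\Gamma$ is well defined and
continuous.

A {\it character of degree $j$} is a nonzero rational linear functional on
$\g_j$ that vanishes on $\g_j\cap[\g,\g]$. A sequence
$g_m=\exp\sum_jP_{m,j}$ in $G[n]$ is {\it irrational at scale $N_m$} if
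there is no character $\xi$, of any degree $j$, for which $\xi(P_{m,j})$ is
degenerate at this scale. For $g\in G[n]$ and
$x=(x_1,\dots,x_k)\in(\Z^n)^k$, define $g^x\in G[k]$ by
$g^x(v)=g(v\cdot x)$.

\begin{lemma}\label{LEM:COUNT}
Let $(g_m)$ be irrational at scale $N_m$, let $k,M\ge1$, and let $x$ be
uniform in $([N_m]^n)^k$. Then the distribution of
$(x\bmod M,\ g_m^x\Gamma[k])$ tends to the uniform distribution on
$(\Z_M^n)^k\times G[k]/\Gamma[k]$.
\end{lemma}

\begin{proof}
Fix a residue class and write $x=z+My$. The map $y\mapsto g_m^{z+My}$ is a
polynomial sequence in $G[k]$. Suppose that it does not equidistribute.
By Theorem \ref{THM:EQUI}, there is a nonzero rational functional $\eta$ on
the Lie algebra of $G[k]$, vanishing on commutators, such that
$\eta(\log g_m^x)$ is degenerate as a polynomial in $y$, and hence in $x$.

Write $\eta(\sum_\beta A_\beta v^\beta)=\sum_\beta\xi_\beta(A_\beta)$, where
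$\xi_\beta$ is a functional on $\g_{|\beta|}$. Since
$[Av^\alpha,A'v^{\beta-\alpha}]=[A,A']v^\beta$, every nonzero $\xi_\beta$ is
a character. Fix one of them, and let $j=|\beta|$. Expand
\[
P_{m,j}(v\cdot x)=\sum_{|\alpha|=j}v^\alpha P^\alpha_m(x_1,\dots,x_k).
\]
Then $\xi_\beta(P_m^\beta)$ is the part of $\eta(\log g_m^x)$ that has degree
$\beta_i$ in $x_i$ for every $i$. So it is degenerate. Setting
$x_1=\dots=x_k$ turns it into a multinomial coefficient times
$\xi_\beta(P_{m,j})$. This contradicts irrationality.
\end{proof}

Periodic irrational sequences were constructed in the filtered setting by
Candela and Sisask \cite{CS}. We need a graded version, which can be
obtained from a differential equation.

\begin{lemma}\label{LEM:PER}
For every graded $G$ and every lattice $\Gamma$, there are $g_p\in G[1]$ such
that $g_p(x+p)\Gamma=g_p(x)\Gamma$ for all $x\in\Z$, and $(g_p)$ is irrational
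at scale $p$ along every sequence of primes tending to infinity.
\end{lemma}

\begin{proof}
Let $b(\tau)$ be a polynomial curve in $\g$. The solution of
$y^{-1}y'=b$, $y(0)=1$, is $y=\exp Y$, where $Y(0)=0$ and
\begin{equation}\label{EQ:MAGNUS}
Y'=\frac{{\rm ad}\,Y}{1-e^{-{\rm ad}\,Y}}\,b=b+\tfrac12[Y,b]+\cdots.
\end{equation}
This is a finite sum with rational coefficients. Its $\g_j$-component
involves only components of $Y$ of lower degree, so $Y$ is found by
successive integrations of polynomials.

Given $A_j\in\g_j$, let $g$ be the solution for
$b(\tau)=\frac1p\sum_j\tau^{j-1}A_j$. Induction on $j$ in \eqref{EQ:MAGNUS}
shows that $\log g(\tau)=\sum_jB_j\tau^j$ with $B_j\in\g_j$, so $g\in G[1]$.
Moreover, $\xi(B_j)=\xi(A_j)/(jp)$ for every character $\xi$ of degree $j$.

The curve $y(\tau)=g(x)^{-1}g(x+p\tau)$ is the solution for
$b(\tau)=\sum_j(x+p\tau)^{j-1}A_j$. Use coordinates with respect to the
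homogeneous basis of $\Lambda$. The coordinates of $\log y(1)$ are fixed
polynomials, with rational coefficients, in $x$, $p$ and the coordinates
of the $A_j$. They vanish when all $A_j$ are zero. Hence there is a
positive integer $D$, independent of $p$, such that
$y(1)\in\exp\Lambda\subseteq\Gamma$ whenever $x\in\Z$ and all coordinates of
the $A_j$ are multiples of $D$.

Choose these coordinates to be $D\lfloor p\alpha_i\rfloor$, where
$1,\alpha_1,\alpha_2,\dots$ are linearly independent over $\Q$, and let
$g_p=g$. Then $g_p$ is periodic modulo $\Gamma$. For every character $\xi$ of
degree $j$, the number $\xi(B_j)$ has an irrational limit as $p\to\infty$.
So $\xi(B_j)x^j$ is not degenerate.
\end{proof}

\subsection{From boxes to groups}

Let $K$ be a finite set, and let $\Delta$ be the simplex of probability
distributions on $K$. Let $\Theta$ be a map from an abelian group to
$\Delta$, and let $B$ be a finite subset of this group. For
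$\uu=(u_1,\dots,u_q)$ with $u_i\in\Z^k$, define a distribution on $K^q$ by
\[
\mu_\uu(\Theta,B)=\E_{x\in B^k}\,
\Theta(u_1\cdot x)\otimes\dots\otimes\Theta(u_q\cdot x).
\]
We omit $B$ if it is the whole group. Note that
\begin{equation}\label{EQ:LIP}
\|\mu_\uu(\Theta,B)-\mu_\uu(\Theta',B)\|_1\le
\sum_i\E_{x\in B^k}\|\Theta(u_i\cdot x)-\Theta'(u_i\cdot x)\|_1.
\end{equation}

Given $n$ and $L$, we define boxes of {\it levels} $j=0,\dots,L$ by
\[
Q_m=\prod_{\ell\in\Pi,\ \ell\le m}\ell^m,\qquad
N_{m,j}=(mQ_m)^{L+1-j},\qquad B_{m,j}=Q_m^j\cdot[N_{m,j}]^n.
\]
Each $Q_m$ is a unit of $R$, and the entries of the vectors in $B_{m,j}$ are
at most $N_{m,0}/m^j$.

\begin{prop}\label{PROP:TRANS}
For every nil-family $\NN$ of maps $\Z^n\to\Delta$ there is a number $d_0$
with the following property. Let $L\ge1$, and let $(\Theta_m)$ be a sequence
in $\NN$. Then for all but at most $d_0$ levels $j\in[L]$ there are a
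$\Pi$-free $M$ and maps $\theta_p:\ \Z_M^n\times\Z_p\to\Delta$ such that, for
every tuple $\uu$ of integer vectors,
\[
\lim_{p\to\infty}\mu_\uu(\theta_p)=\lim_m\mu_\uu(\Theta_m,B_{m,j}).
\]
\end{prop}

\begin{proof}
A {\it presentation at level $j$} consists of a graded group $G$, a lattice
$\Gamma$, a $\Pi$-free $M$, a continuous map
$F:\ \Z_M^n\times G/\Gamma\to\Delta$, and a sequence $g_m\in G[n]$, such that
for every constant $c$,
\[
\lim_m\ \max_{\|x\|_\infty\le cN_{m,j}}
\bigl\|\Theta_m(Q_m^jx)-F(x\bmod M,\ g_m(x)\Gamma)\bigr\|_1=0.
\]
It is {\it irrational} if $(g_m)$ is irrational at scale $N_{m,j}$.

\smallskip
{\it Level $0$.} Write $\Theta_m(x)=F_m(g_m(x)\Gamma)$ as in the definition
of a nil-family. Factor $g_m(0)=\kappa_m\beta_m$, with $\kappa_m$ in a fixed
compact set and $\beta_m\in\Gamma$. Replacing $g_m$ by
$\kappa_m^{-1}g_m\beta_m^{-1}$ and $F_m$ by $F_m(\kappa_m\,\cdot)$, we may
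assume $g_m(0)=1$. By equicontinuity, $F_m$ has a uniform limit $F$. We
have $\log g_m=\sum_{i\ge1}P_{m,i}$, where $P_{m,i}$ is homogeneous of degree
$i$ with coefficients in $\g_{(i)}$.

Form the graded Lie algebra $\hat\g=\bigoplus_{i\ge1}\g_{(i)}\zeta^i$, where
$\zeta$ is an indeterminate. Setting $\zeta=1$ gives a rational
homomorphism $\hat G\to G$, which maps some lattice of $\hat G$ into
$\Gamma$. It maps $\exp\sum_iP_{m,i}\zeta^i\in\hat G[n]$ to $g_m$. Pulling
back $F$, we get a presentation at level $0$ with $M=1$. We put
$d_0=\dim\hat G$, which depends only on $\NN$.

\smallskip
{\it From level $j$ to level $j+1$.} Suppose first that the presentation at
level $j$ is irrational. The residue of $Q_m$ modulo $M$ has the same value
$Q$ for most $m$. So $g_m(Q_mx)$ and $F(Qz,\cdot)$ give a presentation at
level $j+1$ with the same group.

Now suppose that $\xi(P_{m,i})$ is degenerate for some character $\xi$ of
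degree $i$. Extend $\xi$ by zero on the other summands. Its kernel $\g'$ is a
graded rational ideal of codimension $1$; let $G'=\exp\g'$. Choose a
rational $w\in\g_i$ with $\xi(w)=1$. For some positive integer $D$ and most
$m$, we can write $\xi(P_{m,i})=\sigma_m+\rho_m$. Here both terms are
homogeneous of degree $i$, the coefficients of $\sigma_m$ are
$O(N_{m,j}^{-i})$, and those of $\rho_m$ lie in $\frac1D\Z$. Passing to a
multiple of $D$, we may assume $\exp(Dw)\in\Gamma$. Define $g_m'$ by
\[
g_m(x)=\exp(\sigma_m(x)w)\,g'_m(x)\,\exp(\rho_m(x)w).
\]
Applying $\xi\circ\log$, which is a homomorphism, we see that
$g_m'\in G'[n]$.

The coefficients of $D\rho_m$ modulo $D^2$ are the same for most $m$. Hence
there are rational elements $\beta(z)\in G$, for $z\in\Z_{D^2}^n$, such that
$\exp(\rho_m(x)w)\Gamma=\beta(x\bmod D^2)\Gamma$ for all $x$ and most $m$. The
group $\Gamma'=G'\cap\bigcap_z\beta(z)\Gamma\beta(z)^{-1}$ is a lattice in
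$G'$, and the maps $g'\Gamma'\mapsto g'\beta(z)\Gamma$ are well defined and
continuous.

Substitute $x=Q_mx'$, where $\|x'\|_\infty\le cN_{m,j+1}$. Then
$\|x\|_\infty\le cN_{m,j}/m$, so $\sigma_m(x)\to0$ uniformly. As $G/\Gamma$ is
compact, the factor $\exp(\sigma_m(x)w)$ can be dropped. Let $M'$ be the
largest $\Pi$-free divisor of $MD^2$. For most $m$, the number $Q_m$ has a
fixed residue $Q$ modulo $MD^2$ and is divisible by $MD^2/M'$. So
$x\bmod MD^2$ is a fixed function of $z=x'\bmod M'$. Therefore
\[
F'(z,g'\Gamma')=F\bigl(Qz\bmod M,\ g'\beta(Qz\bmod D^2)\Gamma\bigr)
\]
and the sequence $g'_m(Q_mx')$ give a presentation at level $j+1$, with the
smaller group $G'$.

\smallskip
{\it Irrational levels.} The dimension never increases, and it drops after
each presentation that is not irrational. In dimension $0$ every
presentation is irrational. So all but at most $d_0$ levels in $[L]$ have
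an irrational presentation. At such a level $j$, Lemma \ref{LEM:COUNT} gives
\[
\lim_m\mu_\uu(\Theta_m,B_{m,j})=\E_{z\in(\Z_M^n)^k}
\int_{G[k]/\Gamma[k]}\bigotimes_iF(u_i\cdot z,\ g(u_i)\Gamma)\,dg.
\]
Take $g_p$ from Lemma \ref{LEM:PER}, and put
$\theta_p(z,x)=F(z,g_p(x)\Gamma)$ for $z\in\Z_M^n$ and $x\in\Z_p$. For each
fixed $z\in(\Z_M^n)^k$, apply Lemma \ref{LEM:COUNT} to $(g_p)$, in one
variable and with modulus $1$. It shows that $\mu_\uu(\theta_p)$ tends to the
same expression along every sequence of primes tending to infinity.
\end{proof}

\subsection{Non-proportional forms}

We can now approximate the statistics of $X$ on pairwise non-proportional
forms. Let $Y$ be an observable of rank $1$ with values in a finite set
$K$. If $u_1,\dots,u_q$ are primitive, let $\lambda_\uu$ denote the
distribution of $(Y[u_1],\dots,Y[u_q])$.

\begin{prop}\label{PROP:INDEP}
Let $\LL$ be a finite set of $q$-tuples of pairwise non-proportional
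primitive vectors in $\Z^k$, and let $\eta>0$. For every large enough $n$
there are a $\Pi$-free $M$ and maps $\theta_p:\ \Z_M^n\times\Z_p\to\Delta$ such
that
\[
\limsup_{p\to\infty}\|\mu_\uu(\theta_p)-\lambda_\uu\|_1\le\eta
\qquad(\uu\in\LL).
\]
\end{prop}

\begin{proof}
Put $\eps=\eta/(6q|\LL|)$. Let $\theta$ be the conditional distribution of $Y$
given $\ZZ$. It is an observable of rank $1$ with values in $\Delta$, and by
Lemma \ref{LEM:CHAR},
\begin{equation}\label{EQ:LAMBDA}
\lambda_\uu=\E\bigl(\theta[u_1]\otimes\dots\otimes\theta[u_q]\bigr).
\end{equation}
By the definition of $\ZZ$, there are finitely many dual observables
$\DD^{a^1}\phi_1,\dots,\DD^{a^b}\phi_b$ and a Lipschitz map
$\Psi:\ [-1,1]^b\to\Delta$ such that
\[
\E\bigl\|\theta-\Psi(\DD^{a^1}\phi_1,\dots,\DD^{a^b}\phi_b)\bigr\|_1\le\eps.
\]
Take $\delta_n$ from Lemma \ref{LEM:UNI}, with $r$ at least $2k$ and at least
four times the length of each $a^i$. The implied constants below depend
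only on the data chosen so far, and not on $n$, $L$ or $m$.

Let $L$ be arbitrary for the moment, let $m$ be large, and put $N=N_{m,0}$.
For primitive $v\in\Z^n$, set $\Theta^\circ(v)=\theta[v]$ and
$\phi_i^\circ(v)=\phi_i[v]$. On the other vectors, give these functions
constant values in $\Delta$ and $[-1,1]$, respectively. Define
\[
\Theta'_m(v)=\Psi\bigl(\DD_N^{a^1}\phi_1^\circ(v),\dots,
\DD_N^{a^b}\phi_b^\circ(v)\bigr).
\]
All these functions depend on $X$.

Since $Q_m$ is a unit of $R$, a random $2k$-tuple from $B_{m,j}$ is unimodular
with probability at least $1-\delta_n$. Apply Lemma \ref{LEM:AVG}(b), with
$x$ empty, to each coordinate of the tensor product in \eqref{EQ:LAMBDA}. By
ergodicity,
\[
\E\|\mu_\uu(\Theta^\circ,B_{m,j})-\lambda_\uu\|_1=O(\sqrt{\delta_n}).
\]
Next, fix a primitive $v\in[-N,N]^n$. Apply Lemma \ref{LEM:AVG}(b) to the
observables \eqref{EQ:CUBE}, with $x=v$ and with the random tuple $y+y'$
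occurring in $\DD_N^a$. Its hypothesis holds by Lemma \ref{LEM:UNI}. We get
$\E|\DD_N^{a^i}\phi_i^\circ(v)-(\DD^{a^i}\phi_i)[v]|\le2\sqrt{\delta_n}$, and hence
\[
\E\|\Theta_m'(v)-\Theta^\circ(v)\|_1\le\eps+O(\sqrt{\delta_n}).
\]
For $j\ge1$ and uniform $x\in B_{m,j}^k$, the vector $u_i\cdot x$ lies in
$[-N,N]^n$, and it is primitive with probability at least $1-\delta_n$. So
\eqref{EQ:LIP} shows that, once $n$ is large enough,
\begin{equation}\label{EQ:LEVELS}
\E\|\mu_\uu(\Theta_m',B_{m,j})-\lambda_\uu\|_1\le2q\eps
\qquad(\uu\in\LL,\ j\in[L]).
\end{equation}

Fix such an $n$. Apply Lemma \ref{LEM:DUAL} to each $a^i$ with a small enough
error, and compose with $\Psi$. This gives a nil-family $\NN$ such that, for
large $N$, for every outcome of $X$, and for every probability measure $\nu$
on the box, some member of $\NN$ is within $\eps$ of $\Theta_m'$ in $L^1(\nu)$.
The family $\NN$ does not depend on $L$. We can therefore take $d_0$ from
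Proposition \ref{PROP:TRANS}, and only now set $L=2d_0+1$.

For each large $m$, use \eqref{EQ:LEVELS} to fix an outcome of $X$ with
\[
\E_{j\in[L]}\sum_{\uu\in\LL}
\|\mu_\uu(\Theta_m',B_{m,j})-\lambda_\uu\|_1\le2q|\LL|\eps.
\]
Let $\nu$ be the distribution of $u_i\cdot x$, where $j\in[L]$, $\uu\in\LL$,
$i\in[q]$ and $x\in B_{m,j}^k$ are chosen uniformly. Choose $\Theta_m\in\NN$ for
this $\nu$. By \eqref{EQ:LIP}, the last inequality holds for $\Theta_m$ with
$3q|\LL|\eps$ on the right. At least half of the levels satisfy the
conclusion of Proposition \ref{PROP:TRANS}. For one of them,
\[
\lim_m\sum_{\uu\in\LL}\|\mu_\uu(\Theta_m,B_{m,j})-\lambda_\uu\|_1
\le6q|\LL|\eps=\eta.
\]
The maps $\theta_p$ belonging to this level are as required.
\end{proof}

\subsection{Arbitrary forms}

It remains to round $\theta_p$ to a coloring, and to reproduce the
correlations among the colors of the multiples of a vector. For multiples
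by units of $R$ we use random priorities, a device familiar from min-wise
hashing \cite{Bro}. For the other multiples we enlarge the modulus.

\begin{proof}[Proof of Theorem \ref{THM:APPROX}]
By ergodicity, $X(0)$ is almost surely constant. At the end we give $0$ this
color, which changes the statistics of nonzero forms by $O(1/p)$. So we may
assume that $\WW$ is a nonempty subset of $R^k\setminus\{0\}$. Write each
$w\in\WW$ as
\[
w=d\sigma u_i\qquad(d\in H,\ \sigma\in S,\ i\in[q]).
\]
Here $u_1,\dots,u_q$ are primitive and pairwise non-proportional, $H$ is a
finite set of $\Pi$-free integers, and $S$ is a finite set of units of $R$
containing $1$.

Fix $\eta>0$. The group generated by $S$ is finitely generated and abelian.
So it has a finite nonempty subset $T$ for which the sets
\[
I=\bigcap_{\sigma\in S}\sigma T^{-1},\qquad
U=\bigcup_{\sigma\in S}\sigma T^{-1}
\]
satisfy $|I|\ge(1-\eta)|U|$. Let $K=C^{H\times T}$, and consider the observable
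\[
Y=\bigl(X(d\tau e_1)\bigr)_{d\in H,\ \tau\in T}.
\]
We apply Proposition \ref{PROP:INDEP} to the tuples
$(u_1/\tau_1,\dots,u_q/\tau_q)$, with $\tau_i\in T$. To make them integral, we
multiply them by a common unit of $R$. For large $p$ this affects neither
$\mu_\uu(\theta_p)$ nor $\lambda_\uu$. We choose $n$ so large that
$q\sum_\ell\ell^{-n}\le\eta$, and we obtain $M$ and maps $\theta_p$ on
$A=\Z_M^n\times\Z_p$. For large $p$, the units in $S$ and $T$ act as
automorphisms of $A$.

\smallskip
{\it The coloring.} For each $b\in A$, choose an element $Y'(b)\in K$ with
distribution $\theta_p(b)$, and a uniform priority $\rho(b)\in[0,1]$, all
independently. Let $\tau(b)$ be the element $\tau\in T$ that maximizes
$\rho(b/\tau)$, with ties broken in a fixed order.

Put $M'=M\prod_{d\in H}d$ and $A'=\Z_{M'}^n\times\Z_p$, and let
$c\mapsto\bar c$ be the projection $A'\to A$. Call $c=(z,x)\in A'$
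{\it regular} if $\gcd(z_1,\dots,z_n,M')=1$. For regular $c$ and $d\in H$, the
element $dc$ determines $d=\gcd(dz_1,\dots,dz_n,M')$. It then determines $x$
and $z\bmod M'/d$, and hence $\bar c$. So we can define
\[
f(dc)=Y'\bigl(\bar c/\tau(\bar c)\bigr)_{d,\,\tau(\bar c)}
\qquad(d\in H,\ c\text{ regular}).
\]
The remaining elements of $A'$ get a fixed color.

\smallskip
{\it Expected densities.} Let $a\in(A')^k$ be uniform. Put
$b_i=\overline{u_i\cdot a}$ and $\tau_i=\tau(b_i)$. Each $u_i\cdot a$ is uniform
in $A'$, so all of them are regular with probability at least $1-\eta$. The
points $\kappa b_i$, for $\kappa\in U$ and $i\in[q]$, are distinct with
probability $1-O(1/p)$, since they are values of distinct linear forms.

Given any $a$ for which they are distinct, the $\tau_i$ are independent and
uniform in $T$, and they are independent of $Y'$. Hence the distribution of
\begin{equation}\label{EQ:PAIR}
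\bigl(\tau_i,\ Y'(b_i/\tau_i)\bigr)_{i\in[q]}
\end{equation}
is within $\eta+o(1)$ in total variation of the distribution of
\begin{equation}\label{EQ:PAIR2}
\bigl(\tau_i,\ Y[u_i/\tau_i]\bigr)_{i\in[q]},
\end{equation}
where in \eqref{EQ:PAIR2} the $\tau_i$ are uniform and independent of each other
and of $X$. From either family we read off a coloring of $\WW$. The color of
$w=d\sigma u_i$ is the $(d,\sigma\tau_i)$-coordinate of the $i$-th element of $K$,
or a fixed color if $\sigma\tau_i\notin T$.

In \eqref{EQ:PAIR2} we have $\tau_i^{-1}\in I$ for all $i$ with probability at
least $1-q\eta$. Then $\sigma\tau_i\in T$ for all $\sigma\in S$, and the color
read off is $X(d\sigma\tau_i\cdot u_i/\tau_i)=X(w)$.

In \eqref{EQ:PAIR}, with probability at least $1-q\eta-o(1)$, the highest
priority in $Ub_i$ is attained in $Ib_i$ for every $i$. It is then attained at
$b_i/\tau_i$, and $\tau(\sigma b_i)=\sigma\tau_i$ for all $\sigma\in S$. If moreover
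$u_i\cdot a$ is regular, then so is $\sigma u_i\cdot a$, and
\[
f(w\cdot a)=Y'(b_i/\tau_i)_{d,\,\sigma\tau_i},
\]
which is the color read off. Altogether, for every $h$ as in the theorem,
\[
|\E\,t(h,f)-\E h(X)|\le(2q+2)\eta+o(1).
\]

\smallskip
{\it Concentration.} The color of an element with last coordinate $x$ depends
only on the pairs $(Y'(b),\rho(b))$ for which the last coordinate of $b$ is
$x/(d\tau)$, with $d\in H$ and $\tau\in T$. Two independent samples
$a,a'\in(A')^k$ therefore involve disjoint sets of such pairs with probability
$1-O(1/p)$. So $t(h,f)$ has variance $O(1/p)$. There are only finitely many
patterns on $\WW$, so for large $p$ some outcome $f$ has all their densities
within $o(1)$ of their expectations. Since $M'$ is $\Pi$-free, taking
$\eta=\eps/(2q+3)$ completes the proof.
\end{proof}

\section{A Positivstellensatz for linear patterns}

Call a quantum pattern $h$ {\it valid} if $t(h,f_m)\ge-o(1)$ for every sequence
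of colorings $f_m$ of an admissible sequence of groups. For $R=\Z$, this says
that $t(h,f)\ge0$ for every coloring of every finite abelian group. For $R=\Q$,
Theorem \ref{THM:MAIN} shows that it is enough to check the condition on the
groups $\Z_p$. Polynomial inequalities between densities are included, since a
product of densities is the density of a product in disjoint variables.

If $h$ is equivalent to a sum of squares, then it is valid. Such a
representation is what we mean by a Cauchy--Schwarz proof. The converse holds
up to an arbitrarily small constant.

\begin{theorem}\label{THM:POS}
For a quantum pattern $h$, the following are equivalent:

\smallskip
{\rm(a)} $h$ is valid;

\smallskip
{\rm(b)} for every $\eps>0$, the quantum pattern $h+\eps$ is equivalent to a sum
of squares;

\smallskip
{\rm(c)} for every $\eps>0$, there are $g,g_1,\dots,g_r\in\QQ$ and
$\gamma_1,\dots,\gamma_r\in\GL$ such that
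\[
h+\eps=g^2+\sum_{i=1}^r(g_i-g_i^{\gamma_i}).
\]
\end{theorem}

\begin{proof}
The implications (c)$\Rightarrow$(b)$\Rightarrow$(a) are clear. Let $\KK$ be the
convex cone of quantum patterns that are equivalent to a pointwise nonnegative
one. A nonnegative quantum pattern has a square root in $\QQ$, so (c) says that
$h+\eps\in\KK$ for all $\eps>0$.

Suppose that $h+\eps\notin\KK$. All quantum patterns are bounded, so $1$ is an
algebraic interior point of $\KK$. By the Hahn--Banach theorem, there is a
nonzero linear functional $\Phi$ that is nonnegative on $\KK$ and satisfies
$\Phi(h+\eps)\le0$. Necessarily $\Phi(1)>0$, and we may assume $\Phi(1)=1$. The
cone $\KK$ contains $\pm(g-g^\gamma)$ and $g^2$ for all $g$ and $\gamma$. Hence
$\Phi$ is a flatly reflection positive parameter. By Proposition
\ref{PROP:MIX}, it lies in the closed convex hull of the limits of colorings.
Since $\Phi(h)\le-\eps$, one of these limits is negative at $h$. So $h$ is not
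valid.
\end{proof}

Let ${\rm sos}_R(h)$ be the supremum of those $c\in\R$ for which $h-c$ is
equivalent, over $R$, to a sum of squares. Bounding the sets of linear forms and
the substitutions that may be used gives a hierarchy of finite semidefinite
programs, whose values increase to ${\rm sos}_R(h)$. Flat squares suffice by
Theorem \ref{THM:POS}, so even the corresponding linear programs have this limit.

\begin{corollary}\label{COR:OPT}
Let $h$ be a quantum pattern whose linear forms have integer coefficients.

\smallskip
{\rm(a)} We have
\[
\lim_{p\to\infty}\ \min_{f:\ \Z_p\to C}t(h,f)={\rm sos}_\Q(h).
\]
The limit is the same along every sequence of nontrivial finite abelian groups
whose orders have smallest prime factors tending to infinity.

\smallskip
{\rm(b)} The infimum of $t(h,f)$ over all colorings of all finite abelian groups
is ${\rm sos}_\Z(h)$. There is an algorithm that, given $h$ with rational values
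and a rational $\eps>0$, computes this infimum with error at most $\eps$.
\end{corollary}

\begin{proof}
(a) The groups in question form admissible sequences for $R=\Q$, so the lower
limit is at least ${\rm sos}_\Q(h)$. If $c>{\rm sos}_\Q(h)$, then $h-c$ is not
valid, by Theorem \ref{THM:POS}. Passing to a convergent subsequence, we get a
limit $\Phi$ with $\Phi(h)<c$. Theorem \ref{THM:MAIN}(f) gives colorings of $\Z_p$
with $t(h,f_p)<c$ for all large $p$. A finite abelian group of order divisible by
$p$ has $\Z_p$ as a quotient, and pulling back a coloring preserves densities.
This gives the upper bound in the general case too.

(b) The first assertion is Theorem \ref{THM:POS} for $R=\Z$. Enumerating the
colorings of all finite abelian groups gives upper bounds converging to the
infimum. For lower bounds, enumerate all rational $c$, rational-valued $g_i$ and
$\gamma_i\in\GL$, and test whether $h-c-\sum_i(g_i-g_i^{\gamma_i})\ge0$ pointwise.
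Each test is finite. By Theorem \ref{THM:POS}(c) and rational approximation of
the $g_i$, every rational $c$ below the infimum is eventually confirmed. Stop
when the two bounds differ by at most $\eps$.
\end{proof}

For $R=\Z$, the constant $\eps$ in Theorem \ref{THM:POS} cannot be omitted. The
existence of an exact representation as a sum of squares, with prescribed forms
and substitutions, is decidable in the theory of real closed fields. If every
valid $h$ had such a representation, we could decide validity by searching for a
representation and for a counterexample at the same time. This would contradict
the undecidability theorem of Li \cite[Theorem 1]{Li}.

\end{document}
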